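# Exact moduli of continuity for Markov local times: all times, arbitrary rebirth, no symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fitzsimmons, Marcus and Rosen found exact spatial moduli of continuity, at almost every time, for the local times of a symmetric Markov process that is reborn with a fixed law. We prove such formulas simultaneously for all time intervals and all points of the state space. The process need not be symmetric, the rebirth law may depend on the past, and the modulus need not be regular. The constant is that of the Gaussian process whose covariance is the symmetrized Green function. We also prove that the local times are jointly continuous if and only if this Gaussian process is continuous. This settles a conjecture of Eisenbaum and Kaspi.

## 1. Introduction

### 1.1 Known results

Let $Y$ be a transient symmetric Borel right process on $S\subset\mathbb R$ with finite lifetime, continuous positive potential densities $u^p$ and jointly continuous local times. Restart it with a fixed law whenever it dies, and let $\tilde L$ be the resulting local time. Fitzsimmons, Marcus and Rosen [FMR, Theorem 4.2] prove that, for intervals $\Delta\subset[0,1]\cap S$, almost surely
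$$
\lim_{h\downarrow0}\ \sup_{x,y\in\Delta,\ 0<|x-y|\le h}\frac{|\tilde L^x_t-\tilde L^y_t|}{\varphi(x,y)}=\sup_{x\in\Delta}\,(2\tilde L_t^x)^{1/2}\quad\text{for almost every }t. \tag{1}
$$
Their hypotheses concern independent Gaussian processes $\eta_0,\eta_p$ with covariances $u^0,u^p$:

- every $a_0\eta_0+a_p\eta_p$ with $a_0^2+a_p^2=1$ has exact uniform modulus $\varphi$ on all such intervals;
- the increment variances are $o(1/\log(1/|x-y|))$;
- $\varphi$ tends to $0$ uniformly at the diagonal.

Their Theorem 4.1 is the analogue for local moduli, and their Section 6 treats partial rebirth. Fitzsimmons and Rosen later obtained such formulas at a hitting time and at inverse local times [FR1], and for Feller Brownian motions at almost every time [FR2]. All of this work rests on isomorphism theorems for an underlying symmetric process, as does the theory without rebirth in [MR1, Chapter 9].

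Less is known without symmetry. Barlow [B] found exact uniform moduli for a class of Lévy processes. Marcus and Rosen [MR2] found exact local moduli for certain non-symmetric kernels. For recurrent processes with a dual, Eisenbaum and Kaspi [EK, Theorem 1.1] proved an upper bound with a non-sharp constant.

Eisenbaum and Kaspi also proved that continuity of an associated Gaussian process implies joint continuity of the local times. They conjectured the converse [EK, Remark 1.4]. It was known for Lévy processes [B] and for symmetric processes (see [MR1]).

### 1.2 Setting

Let $Y$ be a Borel right process with cemetery $\partial$ and lifetime $\zeta\le\infty$. Let $S$ be a set of states, each regular for itself, with a locally compact separable metric $\rho$. Usually $S$ is the whole state space. Let $L^y$ be a local time at $y\in S$. We assume throughout:

**(C)** The function $u(x,y)=E^xL^y_\infty$ is finite and continuous on $S\times S$.

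**(N)** For every finite $F\subset S$ there is $\kappa_F:F\to[0,\infty)$ with $\sum_{x\in F}\kappa_F(x)u(x,y)=1$ for all $y\in F$.

Condition (N) holds if $u$ is symmetric. More generally, it holds if the transpose of $u$ is the Green function of a dual process, as it is for killed Lévy processes. In these cases $\kappa_F$ is the killing rate of the trace of the dual on $F$ (see Section 3).

In general, (N) only restricts the normalization of the local times. Let $\mu$ be a discrete probability measure charging a dense subset of $S$, and put $h(y)=\int u(x,y)\,\mu(dx)$. Then $h$ is positive, and it is continuous because $u(x,y)\le u(y,y)$. The local times $L^y/h(y)$ satisfy (C) and (N), with $\kappa_F$ the entrance distribution of $F$ under $P^\mu$.

Let $\eta$ be the centered Gaussian process with
$$
E\eta_x\eta_y=\tfrac12\big(u(x,y)+u(y,x)\big),
$$
and put $\sigma(x,y)^2=E(\eta_x-\eta_y)^2$. This kernel is positive semidefinite by (7) below.

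A **rebirthed version** of $Y$ consists of $\sigma$-fields $\mathcal G_0\subset\mathcal G_1\subset\cdots$, lives $Y^1,Y^2,\dots$ and random birth times $b_k\in[0,\infty]$ such that:

- $Y^k$ is $\mathcal G_k$-measurable;
- given $\mathcal G_{k-1}$, the life $Y^k$ has law $P^{\mu_k}$ for some $\mathcal G_{k-1}$-measurable initial law $\mu_k$, which may charge $\partial$;
- $b_1=0$, $b_{k+1}\ge b_k+\zeta(Y^k)$, and $b_k\to\infty$ almost surely.

Its local time is
$$
\tilde L_t^x=\sum_kL^x_{(t-b_k)^+}(Y^k).
$$
This includes $Y$ itself (take $b_2=\infty$) and the full and partial rebirths of [FMR]. It also includes recurrent processes: kill at rate $\alpha$, restart at the place of death, and take $u=u^\alpha$.

### 1.3 New results

Let $\varphi$ be any function from pairs of distinct points of $S$ to $(0,\infty]$. For $V\subset S$ and $z\in S$ put
$$
N_V(f)=\lim_{h\downarrow0}\ \sup_{\substack{x,y\in V\\0<\rho(x,y)\le h}}\frac{|f(x)-f(y)|}{\varphi(x,y)},\qquad
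N_z(f)=\limsup_{\substack{(x,y)\to(z,z)\\x\ne y}}\frac{|f(x)-f(y)|}{\varphi(x,y)}.
$$
Empty suprema are $0$. When $\eta$ is continuous, we use the jointly continuous local times supplied by Theorem 3.

**Theorem 1.** *Suppose that $\eta$ is continuous and that $\sigma(x,y)/\varphi(x,y)\to0$ as $(x,y)\to(z,z)$, for every $z\in S$. There is a deterministic function $c:S\to[0,\infty]$ such that almost surely $N_z(\eta)=c(z)$ for all $z$. For every rebirthed version of $Y$, almost surely*
$$
N_z(\tilde L_t-\tilde L_s)=c(z)\sqrt{2(\tilde L_t^z-\tilde L_s^z)} \tag{2}
$$
*simultaneously for all $z\in S$ and $0\le s<t<\infty$ for which the right side is not $\infty\cdot0$.*

**Corollary 2.** *Suppose that $\eta$ is continuous, and take any rebirthed version of $Y$.*

*(a) Let $z\in S$ and $\phi:S\setminus\{z\}\to(0,\infty)$. If $\limsup_{x\to z}|\eta_x-\eta_z|/\phi(x)=1$ almost surely, then almost surely, for all $0\le s<t<\infty$,*
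$$
\limsup_{x\to z}\frac{|(\tilde L^x_t-\tilde L^x_s)-(\tilde L^z_t-\tilde L^z_s)|}{\phi(x)}=\sqrt{2(\tilde L^z_t-\tilde L^z_s)}.
$$

*(b) Let $\Delta\subset S$ be totally bounded, with $\eta$ almost surely uniformly continuous on $\Delta$. If $N_V(\eta)=1$ almost surely for every open ball $V$ of the metric space $\Delta$, then almost surely, for all $0\le s<t<\infty$,*
$$
N_\Delta(\tilde L_t-\tilde L_s)=\sup_{x\in\Delta}\sqrt{2(\tilde L^x_t-\tilde L^x_s)}.
$$

The case $s=0$ contains Theorems 4.1 and 4.2 of [FMR]. (The local limit is printed there as $2(\tilde L^d_t)^{1/2}$; their proof gives $(2\tilde L^d_t)^{1/2}$.) The corollary replaces "almost every $t$" by "every $t$", so it applies at every random time, including those of [FR1]. It also removes symmetry, the fixed rebirth law, the restriction $S\subset\mathbb R$, the logarithmic condition and every hypothesis on $\eta_p$.

**Theorem 3.** *The following are equivalent.*

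1. *$\eta$ has a continuous version.*
2. *$L$ has a version that is almost surely jointly continuous on $[0,\infty]\times S$ under every initial law.*
3. *For every $z\in S$, under $P^z$, $L$ has a version that is jointly continuous on $[0,\zeta)\times S$.*

The new implication is $3\Rightarrow1$. The conjecture of [EK] is deduced from it at the end of Section 5.

**Method.** We use no isomorphism theorem. On a finite set, the local time differs from a martingale by boundary terms, a classical representation (compare [BK]). We compare this martingale with $\eta$ by Lindeberg's method applied to a smoothed maximum, as in [Ch, CCK]. To make the error independent of the dimension, we nest soft maxima along Talagrand's partitions; the recursion has the form familiar from Derrida–Ruelle cascades. An integrality argument shows that the jumps of the martingale are small enough for this comparison.

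Below, $K$ denotes a universal constant that may change from line to line.

## 2. A smooth maximum

We use three standard facts about centered Gaussian families.

**(G1)** *Majorizing measure theorem* [T, Theorem 2.4.1]. Let $(Z_t)_{t\in T}$ be a finite family and $d(s,t)^2=E(Z_s-Z_t)^2$. There are successively finer partitions $\mathcal A_n$ of $T$, with $\mathcal A_0=\{T\}$ and $|\mathcal A_n|\le2^{2^n}$, such that
$$
\max_t\sum_{n\ge0}2^{n/2}\operatorname{diam}\mathcal A_n(t)\le K_0\,E\max_tZ_t .
$$
Here $\mathcal A_n(t)$ is the cell containing $t$, and $K_0$ is universal.

**(G2)** *Concentration* [BLM, Chapter 5]. If a countable family has variances at most $\nu^2$ and $E\sup|Z_t|<\infty$, then $\operatorname{Var}\sup|Z_t|\le\nu^2$. Applying this to finite subfamilies shows that if the mean is infinite, then the supremum is almost surely infinite.

**(G3)** *Sudakov–Fernique inequality* [BLM, Chapter 13]. If $E(Z_s-Z_t)^2\le E(Z'_s-Z'_t)^2$ for all $s,t$, then $E\max Z\le E\max Z'$.

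**Lemma 4.** *Let $T$ be finite. Suppose that $d(s,t)=(E(Z_s-Z_t)^2)^{1/2}$ is a metric and $E\max Z\le\gamma$. For each $\theta>0$ there is a smooth convex $\Phi:\mathbb R^T\to\mathbb R$, whose derivatives of each positive order are bounded, such that*
$$
\max_tx_t\le\Phi(x)\le\max_tx_t+K\gamma^2/\theta. \tag{3}
$$
*Moreover, if $|v_s-v_t|\le d(s,t)^2$ for all $s,t$, then as quadratic forms*
$$
e^{-\theta}\nabla^2\Phi(x)\le\nabla^2\Phi(x+v)\le e^\theta\nabla^2\Phi(x). \tag{4}
$$

*Proof.* Assume $|T|>1$ and put $G=K_0\gamma$. Take the partitions in (G1). We may assume that they eventually consist of singletons. Regard the cells, labelled by their levels, as a tree that stops at singletons.

Set $\Phi_{\{t\}}(x)=x_t$. For a non-singleton cell $C$ of level $n$, with children $C'$, set
$$
\beta_C=\frac{\theta\,2^{n/2}}{G\operatorname{diam}C},\qquad
\Phi_C=\frac1{\beta_C}\log\sum_{C'}e^{\beta_C\Phi_{C'}}.
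$$
Let $\Phi$ be the function at the root. It is a finite composition of smooth functions with bounded derivatives. Since $C$ has at most $2^{2^{n+1}}$ children,
$$
\max_{C'}\Phi_{C'}\le\Phi_C\le\max_{C'}\Phi_{C'}+\frac{2G}\theta\,2^{n/2}\operatorname{diam}C .
$$
Following a maximizing child at each step gives (3), with error at most $2G^2/\theta$.

The transition probabilities $p(C'|C)=e^{\beta_C(\Phi_{C'}(x)-\Phi_C(x))}$ define a probability $p=p_x$ on $T$. View a direction $\xi\in\mathbb R^T$ as a random variable on $(T,p)$. Differentiation gives $\nabla\Phi_C\cdot\xi=E_p(\xi|C)$ and
$$
\nabla^2\Phi_C[\xi,\xi]=\sum_{C'}p(C'|C)\nabla^2\Phi_{C'}[\xi,\xi]
+\beta_C\Big(\operatorname{Var}_p(\xi|C)-\sum_{C'}p(C'|C)\operatorname{Var}_p(\xi|C')\Big).
$$
Write $C^-$ for the parent of $C$, with $\beta_{C^-}=0$ at the root. Multiplying by $p(C)$ and summing over non-singleton cells, we get
$$
\nabla^2\Phi(x)[\xi,\xi]=\sum_C(\beta_C-\beta_{C^-})\,\min_{y\in\mathbb R}\sum_{t\in C}p_x(t)(\xi_t-y)^2. \tag{5}
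$$
The coefficients are nonnegative because $\beta$ increases along branches. In particular $\Phi$ is convex.

Each $\Phi_C$ is nondecreasing, depends only on the coordinates in $C$, and commutes with adding constants. So when $x$ is replaced by $x+v$, the changes in $\Phi_C$ and $\Phi_{C'}$ both lie in $[\min_Cv,\max_Cv]$. Hence $\log p(C'|C)$ changes by at most
$$
\beta_C(\operatorname{diam}C)^2=(\theta/G)\,2^{n/2}\operatorname{diam}C.
$$
Summing along a branch gives $e^{-\theta}p_x\le p_{x+v}\le e^\theta p_x$. Now (4) follows from (5). ∎

## 3. The trace on a finite set

Fix a finite $F\subset S$ and put $F_\partial=F\cup\{\partial\}$. Time-change $Y$ by the inverse of $\sum_{y\in F}L^y$. The result is a right-continuous strong Markov process on the fine support $F$ of this functional [S, §65], hence a finite Markov chain. Its total occupation time at $y$ is $L^y_\infty$. It is therefore transient, with Green matrix $u_F=u|_{F\times F}$ and generator $-u_F^{-1}$.

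Let $q(z,w)$, for $z\in F$ and $w\in F_\partial$, be its jump rates. As a bookkeeping device, put $q(\partial,w)=\kappa_F(w)$, and put $q(z,z)=0$. By (N), $\kappa_F$ is the vector of column sums of $u_F^{-1}$. Thus
$$
\sum_wq(z,w)=\sum_wq(w,z) \tag{6}
$$
for $z\in F$. Summing over $z$ shows that (6) also holds for $z=\partial$.

Set $u(\partial,\cdot)=0$. For $z,w\in F_\partial$ define
$$
v_{zw}=u(w,\cdot)-u(z,\cdot)\in\mathbb R^F,\qquad \Gamma_z=\sum_wq(z,w)\,v_{zw}v_{zw}^{\mathsf T}.
$$
Let $a\in\mathbb R^F$ and $f=u_Fa$, with $f(\partial)=0$. Then $a\cdot v_{zw}=f(w)-f(z)$, and $\sum_wq(z,w)(f(z)-f(w))=a(z)$ for $z\in F$. By (6),
$$
\sum_{z\in F_\partial}a^{\mathsf T}\Gamma_za=\sum_{z,w}q(z,w)(f(w)-f(z))^2=2\,a\cdot f=2\,a^{\mathsf T}u_Fa. \tag{7}
$$
So $\eta$ exists, and $\sum_{z\in F_\partial}\Gamma_z=2\operatorname{Cov}(\eta|_F)$. Let $(W_z)_{z\in F_\partial}$ be independent centered Gaussian vectors with covariances $\Gamma_z$, independent of everything else.

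Write $|\kappa_F|$ for the total mass of $\kappa_F$. Then
$$
\sup_{F\subset V}|\kappa_F|<\infty\quad\text{if $V$ is relatively compact in $S$.} \tag{8}
$$
Indeed, cover $V$ by finitely many sets $V_i$ with $u\ge\varepsilon>0$ on each $V_i\times V_i$. Then (N) gives $\kappa_F(F\cap V_i)\le1/\varepsilon$.

**Lemma 5.** *If $a\in\mathbb Z^F$, then $|a\cdot v_{zw}|\le E(a\cdot\eta)^2$ for all $z,w\in F_\partial$.*

*Proof.* Let $f=u_Fa$, $f(\partial)=0$ and $a(\partial)=-\sum_Fa$. By (6), the identity $a(z)=\sum_wq(z,w)(f(z)-f(w))$ holds on all of $F_\partial$.

For $\min f<s<\max f$, let $U=\{z\in F_\partial:f(z)>s\}$. Sum the identity over $U$ and use (6):
$$
\sum_{z\in U}a(z)=\sum_{z\in U,\ w\notin U}\big[q(w,z)(f(z)-s)+q(z,w)(s-f(w))\big].
$$
One of $U$ and its complement is a nonempty subset of $F$, and the chain must leave it. By (6), the total rates into and out of $U$ are equal, so both are positive. The displayed sum is therefore positive. Being an integer, it is at least $1$. Hence
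$$
E(a\cdot\eta)^2=\sum_{z\in F_\partial}a(z)(f(z)-\min f)=\int_{\min f}^{\max f}\sum_{z:f(z)>s}a(z)\,ds\ge\max f-\min f.\qquad∎
$$

### The martingale

Fix a rebirthed version and a number $n$ of lives. For $r=(k,t)\in\{1,\dots,n\}\times[0,\infty]$, ordered lexicographically, put
$$
\Lambda_r=\sum_{i<k}L_\infty(Y^i)+L_t(Y^k).
$$
Concatenate the traces on $F$ of these $n$ lives. Let $\Theta<\infty$ be the total duration. Let $\ell_t\in\mathbb R^F$ be the vector of occupation times, held constant after $\Theta$. Then $\Lambda_r|_F=\ell_{t(r)}$, where $t(r)=\sum_{y\in F}\Lambda_r^y$ is nondecreasing and has range $[0,\Theta]$.

We use the filtration of the concatenated chain together with the index of its current life. For $z\in F$ and $w\in F_\partial$, let $J_t^{zw}$ count the jumps from $z$ to $w$. Deaths count as jumps to $\partial$, and births are not counted. Given the earlier lives, each trace is a chain with rates $q$. So $J^{zw}_t$ has compensator $q(z,w)\ell_t(z)$. Since $\sum_wq(z,w)v_{zw}=-\mathbf 1_z$, the process
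$$
M_t=\sum_{z,w}\big(J_t^{zw}-q(z,w)\ell_t(z)\big)v_{zw}=\ell_t+\sum_{z,w}J_t^{zw}v_{zw} \tag{9}
$$
is a martingale.

### Tame seminorms

Consider a seminorm $\|f\|=\max_{a\in T}a\cdot f$, where $T\subset\mathbb R^F$ is finite and $0\in T=-T$. Call it **$\gamma$-tame** if there is a centered Gaussian family $(Z_a)_{a\in T}$ with $E\max Z\le\gamma$ and
$$
|(a-a')\cdot v_{zw}|\le d(a,a')^2:=E(Z_a-Z_{a'})^2\qquad(a,a'\in T;\ z,w\in F_\partial).
$$
Then $d$ is a metric, since $u_F$ is invertible. If $T\subset\mathbb Z^F$, Lemma 5 shows that the seminorm is $E\|\eta\|$-tame, with $Z_a=a\cdot\eta$.

For a $\gamma$-tame seminorm,
$$
\sup_t\|M_t-\ell_t\|\le2\pi n\gamma^2,\qquad E\|W_\partial\|\le\sqrt{2\pi|\kappa_F|}\,\gamma^2. \tag{10}
$$
To see this, note that $E\max(Z_a,Z_{a'})=d(a,a')/\sqrt{2\pi}$. Hence $d^2\le2\pi\gamma^2$, and so $\|v_{zw}\|\le2\pi\gamma^2$. The jumps in (9) telescope within each life, which gives the first bound. The second follows from (G3), because
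$$
E\big((a-a')\cdot W_\partial\big)^2\le|\kappa_F|\,d(a,a')^4\le2\pi\gamma^2|\kappa_F|\,d(a,a')^2.
$$

## 4. Comparison with the Gaussian process

**Proposition 6.** *Let $\|\cdot\|$ be $\gamma$-tame. Put $m=E\|\eta\|$ and $\nu^2=\max_{a\in T}E(a\cdot\eta)^2$. Let $\tau\le\tau'\le\Theta$ be stopping times such that every coordinate of $I=\ell_{\tau'}-\ell_\tau$ is at most a constant $A$. Put $X=M_{\tau'}-M_\tau$. Then there is a random variable $B$ with*
$$
\|X\|\le B\le\|X\|+m\sqrt{2(A-\min_FI)}+\sqrt{2\pi A|\kappa_F|}\,\gamma^2 \tag{11}
$$
*and, for every $\theta\in(0,1]$,*
$$
E\big|B-m\sqrt{2A}\big|\le K\gamma^2/\theta+\sqrt{2A}\,(6\theta m+2\nu). \tag{12}
$$

*Proof.* Extend $\ell$ and $I$ by $0$ at $\partial$. Put
$$
R=\sum_{z\in F_\partial}\sqrt{A-I(z)}\,W_z,\qquad B=E\big[\|X+R\|\ \big|\ \text{chain}\big].
$$
Jensen's inequality gives $B\ge\|X\|$. By (7), the terms of $R$ with $z\in F$ have total conditional covariance at most $2(A-\min_FI)\operatorname{Cov}(\eta|_F)$. So (G3) and (10) give the upper bound in (11). In the same way, $E\|R\|\le m\sqrt{2A}$.

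Fix $b\ge0$. With $\Phi$ from Lemma 4, put $\Psi(f)=\Phi\big((a\cdot f+b\mathbf 1_{\{a=0\}})_{a\in T}\big)$. Then
$$
0\le\Psi(f)-\max(\|f\|,b)\le K\gamma^2/\theta. \tag{13}
$$
For $f\in\mathbb R^F$ and $r\in[0,\infty)^{F_\partial}$, define
$$
H^\pm(f,r)=E\,\Psi\Big(f+e^{\pm\theta/2}\sum_z\sqrt{r_z}\,W_z\Big).
$$
Let $\nabla$ act on $f$. The heat equation gives
$$
\partial_{r_z}H^\pm=\tfrac12e^{\pm\theta}\sum_wq(z,w)\nabla^2H^\pm[v_{zw},v_{zw}].
$$
By tameness, (4) holds for $\Psi$ and each shift $sv_{zw}$ with $0\le s\le1$. It is preserved by averaging, so it holds for $H^\pm$. Taylor's formula then shows that
$$
\mathcal D^\pm_{zw}=H^\pm(f+v_{zw},r)-H^\pm(f,r)-\nabla H^\pm(f,r)\cdot v_{zw}-\tfrac12e^{\pm\theta}\nabla^2H^\pm(f,r)[v_{zw},v_{zw}]
$$
satisfies $\mathcal D^+_{zw}\le0\le\mathcal D^-_{zw}$.

Apply the change of variables formula to $H^\pm\big(M_t-M_\tau,\ A-(\ell_t-\ell_\tau)\big)$ on $[\tau,\tau']$. By (9), its compensator has density $\sum_wq(z,w)\mathcal D^\pm_{zw}$ while the chain is at $z$. The jumps and rates are bounded and $\tau'-\tau\le A|F|$, so we may take expectations. Using (7), we obtain
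$$
E\Psi(X+e^{\theta/2}R)\le E\Psi(e^{\theta/2}\sqrt{2A}\,\eta),\qquad
E\Psi(X+e^{-\theta/2}R)\ge E\Psi(e^{-\theta/2}\sqrt{2A}\,\eta).
$$
Now use (13), $|e^{\pm\theta/2}-1|\le\theta$ and $E\|R\|\le m\sqrt{2A}$. This gives
$$
\big|E\max(\|X+R\|,b)-E\max(\sqrt{2A}\,\|\eta\|,b)\big|\le\varepsilon:=K\gamma^2/\theta+2\theta m\sqrt{2A}.
$$
Taking $b=0$ gives $EB\ge m\sqrt{2A}-\varepsilon$. Taking $b=m\sqrt{2A}$, and using Jensen's inequality and (G2), gives
$$
E(B-m\sqrt{2A})^+\le\nu\sqrt{2A}+\varepsilon.
$$
Since $|x|=2x^+-x$, (12) follows. ∎

## 5. Joint continuity

In this section, write $\tau_A=\Theta\wedge\inf\{t:\max_F\ell_t\ge A\}$.

**Lemma 7.** *Let $V\subset S$ be totally bounded, with $\eta$ almost surely uniformly continuous on $V$. For every countable $D\subset V$, almost surely*
$$
\lim_{h\downarrow0}\ \sup_r\ \sup_{x,y\in D,\ \rho(x,y)\le h}|\Lambda^x_r-\Lambda^y_r|=0.
$$

*Proof.* By (G2), $g_0=E\sup_V|\eta|$ is finite. By dominated convergence,
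$$
g(h):=E\sup_{x,y\in V,\ \rho(x,y)\le h}|\eta_x-\eta_y|\longrightarrow0\quad\text{as }h\downarrow0. \tag{14}
$$
Let $F\subset D$ be finite. For a seminorm with $T\subset\mathbb Z^F$ we may take $\gamma=m$, and $\nu\le\sqrt{2\pi}\,m$. Proposition 6 with $\theta=1$ gives $E\|M_{\tau_A}\|\le K(m\sqrt A+m^2)$.

First apply this to the maximum norm on $F$. By (10),
$$
A\,P(\tau_A<\Theta)\le E\max_F\ell_{\tau_A}\le K(g_0\sqrt A+ng_0^2).
$$
Next apply it to $\|f\|=\max\{|f(x)-f(y)|:x,y\in F,\ \rho(x,y)\le h\}$. If $2\pi ng(h)^2\le\varepsilon/2$, then (10) and Doob's inequality give
$$
P\Big(\sup_t\|\ell_t\|>\varepsilon\Big)\le\frac{K(g_0\sqrt A+ng_0^2)}A+\frac{K(g(h)\sqrt A+g(h)^2)}\varepsilon .
$$
Let $F\uparrow D$, then $h\downarrow0$, then $A\uparrow\infty$. This proves convergence in probability. Monotonicity in $h$ makes it almost sure. ∎

### Proof of Theorem 3

**$1\Rightarrow2$.** Take $n=1$ and a countable dense set $D\subset S$. By Lemma 7, the map $y\mapsto L^y_\cdot\in C[0,\infty]$ is almost surely uniformly continuous on relatively compact subsets of $D$. It therefore extends continuously to $S$. Applying the lemma with a point $y$ added to $D$ shows that the extension agrees almost surely with $L^y$.

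**$2\Rightarrow3$** is immediate.

**$3\Rightarrow1$.** Fix $z\in S$. For finite $F\ni z$, let $\|f\|=\max_{x\in F}|f(x)-f(z)|$ and $m(F)=E\|\eta\|$. We claim that
$$
\lim_{h\downarrow0}\ \sup\{m(F):\ \rho(x,z)\le h\text{ for all }x\in F\}=0. \tag{15}
$$
Suppose not. Adding a point $x$ to $F$ increases $m(F)$ by at most $\sigma(x,z)$, which tends to $0$ as $x\to z$. So for every sufficiently small $\delta>0$ there are finite sets $F_k\ni z$, shrinking to $z$, with $m(F_k)\to\delta$.

Work under $P^z$ with $n=1$. Choose $A>0$ such that $\Omega_A=\{L^z_\infty>A\}$ has probability $p>0$. Apply Proposition 6 on $F_k$, with $\tau=0$, $\tau'=\tau_A$ and $\gamma=m(F_k)$. Call the resulting variables $B_k$, and note that $\nu\to0$ as $k\to\infty$.

On $\Omega_A$ there is $t_0<\zeta$ with $L^z_{t_0}>A$. Hence $\ell_{\tau_A}=L_{t_k}|_{F_k}$ for some $t_k\le t_0$, and $\max\ell_{\tau_A}=A$. Joint continuity gives $\|\ell_{\tau_A}\|\to0$ and $\min\ell_{\tau_A}\to A$. By (8), (10) and (11),
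$$
\limsup_kB_k\le C\delta^2\quad\text{almost surely on }\Omega_A,
$$
where $C$ does not depend on $\delta$. Fatou's lemma and (12) now give
$$
p\big(\delta\sqrt{2A}-C\delta^2\big)\le K\delta^2/\theta+6\theta\delta\sqrt{2A}.
$$
With $\theta=p/12$, this is false for small $\delta$. This proves (15).

It remains to pass from (15) to sample continuity, which is the classical Itô–Nisio oscillation argument. Let $D\subset S$ be countable and dense, let $S_0\subset S$ be compact, and let $\varepsilon>0$. By (15), $S_0$ is covered by finitely many relatively compact open sets $V_i$ with $E\sup_{x,y\in V_i\cap D}|\eta_x-\eta_y|\le\varepsilon$. The variable
$$
\sup\{|\eta_x-\eta_y|:\ x,y\in V_i\cap D,\ \rho(x,y)\le h\}
$$
has mean at most $\varepsilon$. By (G2), its variance tends to $0$ as $h\downarrow0$. Its limit is therefore at most $\varepsilon$ almost surely. Sufficiently close points of $S_0$ lie in a common $V_i$, and $\varepsilon$ is arbitrary. Thus $\eta$ is almost surely uniformly continuous on $S_0\cap D$. Being continuous in $L^2$, it has a continuous version. ∎

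### The Eisenbaum–Kaspi conjecture

In [EK], $X$ is a recurrent Borel right process with a Borel right dual, and all points are regular and communicate. The metric is given by $d(x,y)^2=E^xL^x_{T_y}$. The conjecture says that joint continuity of the local times implies the majorizing measure condition for $d$. As noted there, that condition is equivalent to continuity, on compact sets, of a Gaussian process with increment metric $d$.

Let $Y$ be $X$ killed on hitting a point $o$. Duality gives (N), and $\sigma=d$ by [EK, Lemma 2.4]. Lemma 5 does not use continuity of $u$. Applied to $Y$ and to its dual, it gives
$$
|u(z,x)-u(z,y)|\le d(x,y)^2,\qquad|u(x,z)-u(y,z)|\le d(x,y)^2.
$$
So (C) holds with $\rho=d$ on every $d$-compact set $S$ not containing $o$.

If the local times of $X$ are jointly continuous for $d$, Theorem 3 shows that $\eta$ is continuous on $S$. The law of the increments of $\eta$ does not depend on $o$, so a second choice of $o$ removes the restriction $o\notin S$. This proves the conjecture. If the potential densities are continuous in the original topology, the same argument applies to compact sets in that topology.

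## 6. Exact moduli

From now on $\eta$ is continuous. For a set $\mathcal P$ of pairs of distinct points, put
$$
\|f\|_{\mathcal P}=\sup_{(x,y)\in\mathcal P}\frac{|f(x)-f(y)|}{\varphi(x,y)}.
$$

**Lemma 8.** *Suppose that $\varphi$ takes values in $\{\lambda^j:j\in\mathbb Z\}\cup\{\infty\}$, where $\lambda>1$. Let $\mathcal P$ be a set of pairs from $F$. Put $m=E\|\eta\|_{\mathcal P}$ and $g=E\max_{\mathcal P}|\eta_x-\eta_y|$. Then $\|\cdot\|_{\mathcal P}$ is $\gamma$-tame with $\gamma=2\sqrt{mg}/(1-\lambda^{-1/2})$.*

*Proof.* Let
$$
T_j=\{\pm(\mathbf 1_x-\mathbf 1_y):(x,y)\in\mathcal P,\ \varphi(x,y)=\lambda^j\},\qquad T=\{0\}\cup\bigcup_j\lambda^{-j}T_j.
$$
Take independent copies $\eta^{(j)}$ of $\eta$. Put $Z_0=0$ and $Z_{\lambda^{-j}a}=\lambda^{-j/2}\,a\cdot\eta^{(j)}$ for $a\in T_j$.

For two elements of $\lambda^{-j}T_j\cup\{0\}$, the tameness inequality is Lemma 5 multiplied by $\lambda^{-j}$. For elements of different classes, it follows by passing through $0$, since the variances add. Finally,
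$$
E\max Z\le\sum_j\lambda^{-j/2}E\max_{a\in T_j\cup\{0\}}a\cdot\eta\le\sum_j\min(\lambda^{j/2}m,\ \lambda^{-j/2}g)\le\gamma.\qquad∎
$$

Let $\mathcal P(V,h)=\{(x,y)\in V^2:0<\rho(x,y)\le h\}$. Call a nonempty $V\subset S$ **admissible** if it is totally bounded, $\eta$ is almost surely uniformly continuous on it, and
$$
\nu(h):=\sup_{\mathcal P(V,h)}\sigma/\varphi\longrightarrow0\quad\text{as }h\downarrow0. \tag{16}
$$
A single countable subset of $\mathcal P(V,h)$ computes $\|f\|_{\mathcal P(V,h)}$ for all continuous $f$: take a countable dense subset of the graph of $1/\varphi$ over $\mathcal P(V,h)$. So for admissible $V$, (G2) gives
$$
N_V(\eta)=c_V:=\lim_{h\downarrow0}E\|\eta\|_{\mathcal P(V,h)}\in[0,\infty]\quad\text{almost surely.} \tag{17}
$$
Put $\omega_V=\sup_r\sup_{x,y\in V}|\Lambda_r^x-\Lambda_r^y|$.

**Proposition 9.** *Let $V$ be admissible, $z\in V$ and $\delta>0$. Almost surely on $\{\omega_V<\delta\}$, the following hold for all increments $f=\Lambda_{r'}-\Lambda_r$ with $r\le r'$.*

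*(a) If $c_V<\infty$, then $N_V(f)\le c_V\big(\sqrt{2f(z)}+8\sqrt\delta\big)$.*

*(b) If $V$ is relatively compact, then $N_V(f)\ge c\big(\sqrt{2f(z)}-8\sqrt\delta\big)$ for every finite $c\in[0,c_V]$.*

*Proof.* Rounding $\varphi$ up to a power of $\lambda$ changes $N_V$ and $c_V$ by a factor of at most $\lambda$. We can let $\lambda\downarrow1$ along a sequence at the end. So assume that $\varphi$ is as in Lemma 8.

**Step 1: finite sets of pairs.** Let $\mathcal P_k\subset\mathcal P(V,1/k)$ be any finite sets with $E\|\eta\|_{\mathcal P_k}\to c<\infty$. Put
$$
\mathcal E_k^\pm=\sup_f\Big(\pm\big(\|f\|_{\mathcal P_k}-c\sqrt{2f(z)}\big)-8c\sqrt\delta\Big)^+,
$$
where $f$ ranges over all increments. We show that $\mathcal E_k^+\to0$ in probability on $\{\omega_V<\delta\}$, and that the same holds for $\mathcal E_k^-$ when $V$ is relatively compact.

Use the trace on the set $F_k$ consisting of $z$ and the points occurring in $\mathcal P_k$. Write $\|\cdot\|=\|\cdot\|_{\mathcal P_k}$. By Lemma 8 and (14), this seminorm is $\gamma_k$-tame with $\gamma_k\to0$. In (12), let $k\to\infty$ and then $\theta\downarrow0$, using (16). For each fixed $A$, and any stopping times allowed in Proposition 6, we get
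$$
E|B-c\sqrt{2A}|\longrightarrow0. \tag{18}
$$

Define the stopping times
$$
\tau^*=\Theta\wedge\inf\{t:\max\ell_t-\min\ell_t\ge\delta\},\qquad
\tau^j=\tau^*\wedge\inf\{t:\ell_t(z)\ge j\delta\},\quad j\ge0.
$$
For $i\le j$, each coordinate of $\ell_{\tau^j}-\ell_{\tau^i}$ is within $2\delta$ of the $z$-coordinate, and the latter is at most $(j-i)\delta$. So Proposition 6 applies with $A_{ij}=(j-i+2)\delta$. By (11) and (18),
$$
E\big(\|M_{\tau^j}-M_{\tau^i}\|-c\sqrt{2A_{ij}}\big)^+\longrightarrow0. \tag{19}
$$
Take $j=i+1$ and apply Doob's inequality to the submartingale $(\|M_{t\wedge\tau^{i+1}}-M_{t\wedge\tau^i}\|-c\sqrt{6\delta})^+$. This gives
$$
\sup_{\tau^i\le t\le\tau^{i+1}}\|M_t-M_{\tau^i}\|\le c\sqrt{6\delta}+o_P(1). \tag{20}
$$
On $\{\ell_{\tau^j}(z)=j\delta\}$, every coordinate of $\ell_{\tau^j}-\ell_{\tau^i}$ is at least $A_{ij}-4\delta$. If $V$ is relatively compact, then (8), (11) and (18) give, on that event,
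$$
\|M_{\tau^j}-M_{\tau^i}\|\ge c\sqrt{2A_{ij}}-c\sqrt{8\delta}-o_P(1). \tag{21}
$$

The variable $\ell_\Theta(z)$ is finite and does not depend on $k$. It therefore suffices to work on $\{\omega_V<\delta,\ \ell_\Theta(z)<J\delta\}$ for a fixed integer $J$. On this event $\tau^*=\Theta$, and only finitely many indices $i,j$ occur.

Given $s\le t\le\Theta$, put $f=\ell_t-\ell_s$, $i=\lfloor\ell_s(z)/\delta\rfloor$ and $j=\lfloor\ell_t(z)/\delta\rfloor$. Then
$$
s\in[\tau^i,\tau^{i+1}],\quad t\in[\tau^j,\tau^{j+1}],\quad\ell_{\tau^j}(z)=j\delta,\quad0\le A_{ij}-f(z)\le3\delta.
$$
By (10), (19) and (20), uniformly in $s$ and $t$,
$$
\|f\|\le c\sqrt{2f(z)}+3c\sqrt{6\delta}+o_P(1).
$$
If $V$ is relatively compact, (21) likewise gives
$$
\|f\|\ge c\sqrt{2f(z)}-c\sqrt{8\delta}-2c\sqrt{6\delta}-o_P(1).
$$
Both $3\sqrt6$ and $\sqrt8+2\sqrt6$ are less than $8$. This completes Step 1.

**Step 2: proof of (a).** Take $c=c_V$ and $\varepsilon>0$. Define $\bar{\mathcal E}_k$ in the same way as $\mathcal E_k^+$, using all of $\mathcal P(V,1/k)$. It is an increasing limit of the corresponding quantities for finite sets. We can therefore choose finite $\mathcal P_k$ so large that $E\|\eta\|_{\mathcal P_k}\to c_V$ and
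$$
P(\bar{\mathcal E}_k>\varepsilon,\ \omega_V<\delta)\le P(\mathcal E_k^+>\varepsilon,\ \omega_V<\delta)+1/k.
$$
The right side tends to $0$ by Step 1. Since $N_V\le\|\cdot\|_{\mathcal P(V,1/k)}$ for every $k$, (a) follows.

**Step 3: proof of (b).** It suffices to treat each rational $c\in[0,c_V]$. Adding one pair from $\mathcal P(V,1/k)$ to $\mathcal P$ increases $E\|\eta\|_{\mathcal P}$ by at most $\nu(1/k)$. So there are finite $\mathcal P_k\subset\mathcal P(V,1/k)$ with $E\|\eta\|_{\mathcal P_k}\to c$. Along a subsequence, $\mathcal E_k^-\to0$ almost surely on $\{\omega_V<\delta\}$. Since $N_V(f)\ge\limsup_k\|f\|_{\mathcal P_k}$ for every $f$, (b) follows. ∎

### Proof of Theorem 1

By compactness, every nonempty relatively compact set is admissible. Let $\mathcal B$ be a countable base of nonempty relatively compact open sets, and choose $z_V\in V$ for each $V\in\mathcal B$. We have $N_z=\inf_{z\in V\in\mathcal B}N_V$. So (17) gives the first assertion, with $c(z)=\inf_{z\in V\in\mathcal B}c_V$.

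Outside one null set, the local times of all lives are jointly continuous on $[0,\infty]\times S$, and Proposition 9 holds for every $n$, every pair $(V,z_V)$ and every rational $\delta>0$. Fix an outcome outside this null set. Since $b_k\to\infty$, each $f=\tilde L_t-\tilde L_s$ is an increment of $\Lambda$ for some $n$.

Given $z$, choose $V_i\in\mathcal B$ that contain $z$ and decrease to it, with diameters tending to $0$. Then
$$
\omega_{V_i}\to0,\qquad c_{V_i}\downarrow c(z),\qquad N_{V_i}(f)\downarrow N_z(f),\qquad f(z_{V_i})\to f(z).
$$
Let $i\to\infty$ and then $\delta\downarrow0$ in Proposition 9. Part (a) gives $N_z(f)\le c(z)\sqrt{2f(z)}$ when $c(z)<\infty$. Part (b) gives $N_z(f)\ge c\sqrt{2f(z)}$ for every finite $c\le c(z)$. Together these prove (2). ∎

### Proof of Corollary 2

The condition on $\sigma/\varphi$ is automatic in both parts. Suppose that $\sigma/\varphi\ge\varepsilon$ along a sequence of pairs $(x_k,y_k)$ in the relevant limit. Then the events $\{|\eta_{x_k}-\eta_{y_k}|>2\varphi(x_k,y_k)\}$ have probabilities bounded away from $0$. They occur infinitely often with positive probability, contradicting the assumed Gaussian modulus.

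For (a), apply Theorem 1 with $\varphi(x,z)=\phi(x)$ and $\varphi=\infty$ on all other pairs.

For (b), set $\varphi=\infty$ off $\Delta\times\Delta$. The set $\Delta$ is one of its own balls, so it is admissible. Theorem 1 applies with $c(z)=1$ for $z\in\Delta$. Since $N_\Delta\ge N_z$, this gives the lower bound.

For the upper bound, take a finite $1/k$-net $(z_i)$ of $\Delta$. Let $V_i$ be the open ball in $\Delta$ of radius $2/k$ about $z_i$. Then $N_\Delta=\max_iN_{V_i}$ and $c_{V_i}=1$. By Lemma 7, $\max_i\omega_{V_i}\to0$ almost surely as $k\to\infty$. Proposition 9(a) therefore gives, almost surely,
$$
N_\Delta(f)\le\sup_\Delta\sqrt{2f}+8\sqrt\delta
$$
for all increments $f$ and all rational $\delta>0$. Let $\delta\downarrow0$. ∎

## References

[B] M. T. Barlow, Necessary and sufficient conditions for the continuity of local time of Lévy processes, *Ann. Probab.* 16 (1988), 1389–1427.

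[BK] R. F. Bass and D. Khoshnevisan, Stochastic calculus and the continuity of local times of Lévy processes, *Séminaire de Probabilités XXVI*, Springer, 1992.

[BLM] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[CCK] V. Chernozhukov, D. Chetverikov and K. Kato, Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors, *Ann. Statist.* 41 (2013), 2786–2819.

[Ch] S. Chatterjee, A simple invariance theorem, arXiv:math/0508213.

[EK] N. Eisenbaum and H. Kaspi, On the continuity of local times of Borel right Markov processes, *Ann. Probab.* 35 (2007), 915–934.

[FMR] P. J. Fitzsimmons, M. B. Marcus and J. Rosen, Moduli of continuity for the local times of rebirthed Markov processes, arXiv:2409.00609.

[FR1] P. J. Fitzsimmons and J. Rosen, Ray–Knight theorems for the local times of rebirthed Markov processes, arXiv:2602.16838.

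[FR2] P. J. Fitzsimmons and J. Rosen, Exact moduli of continuity for the local times of Feller Brownian motions, arXiv:2608.14218.

[MR1] M. B. Marcus and J. Rosen, *Markov Processes, Gaussian Processes, and Local Times*, Cambridge University Press, 2006.

[MR2] M. B. Marcus and J. Rosen, Law of the iterated logarithm for $k/2$-permanental processes and the local times of related Markov processes, *Mem. Amer. Math. Soc.*; arXiv:2302.10262.

[S] M. Sharpe, *General Theory of Markov Processes*, Academic Press, 1988.

[T] M. Talagrand, *Upper and Lower Bounds for Stochastic Processes*, Springer, 2014.
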